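\documentclass[12pt]{amsart}
\usepackage{amscd,amssymb}
\usepackage{times}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\DA}{\operatorname{DA}}
\newcommand{\DM}{\operatorname{DM}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\hocolim}{\operatorname{hocolim}}
\newcommand{\gm}{{\operatorname{gm}}}
\newcommand{\by}[1]{\overset{#1}{\longrightarrow}}
\newcommand{\iso}{\by{\sim}}

\newcommand{\sA}{\mathcal{A}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\sZ}{\mathcal{Z}}

\newcommand{\A}{\mathbf{A}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\G}{\mathbb{G}}
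\renewcommand{\L}{\mathbb{L}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\fS}{\mathfrak{S}}

\newtheorem{Th}{Theorem}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\numberwithin{equation}{subsection}

\begin{document}

\title[Standard conjectures and motivic zeta functions]{The standard conjectures and motivic zeta functions in characteristic $0$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that the standard conjecture of Lefschetz type implies that the motive of any variety
in characteristic $0$ is a successive extension of finite-dimensional motives. It therefore
implies the rationality and the functional equation of Kapranov's zeta function with
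coefficients in Chow motives.
\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction}

Conjectures on algebraic cycles are of two kinds. Those of Hodge and Tate, and the standard
conjecture of Lefschetz type, say that there are enough cycles. Those of Bloch, Beilinson and
Kimura say that there are enough rational equivalences. Over a finite field, Kahn \cite{kahn}
showed that one conjecture of each kind together amount to the full faithfulness of a
triangulated realisation functor, and he pointed out that characteristic $0$ lacks a comparable
picture. Here we prove that, in characteristic $0$, the weakest conjecture of the first kind
implies a conjecture of the second kind, for all varieties.

Let $k$ be a field of characteristic $0$, let $K_0(k)$ be the Grothendieck ring of Chow motives
over $k$ with rational coefficients, and let $\L$ be the Lefschetz motive. The \emph{motivic
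zeta function} of a quasi-projective $k$-variety $X$ is
\[Z(X,t)=\sum_{n\ge 0}[\Sym^n X]\,t^n\in K_0(k)[[t]].\]
By \emph{Conjecture $B$} we mean Grothendieck's standard conjecture of Lefschetz type for all
smooth projective complex varieties. It follows from the Hodge conjecture.

\begin{Th}[cf. \S\ref{s.zeta}]\label{tmain} Assume Conjecture $B$, and let $X$ be a
quasi-projective $k$-variety.\\
a) The motive with compact supports of $X$ is a successive extension, in $\DM_\gm(k,\Q)$, of
objects which are finite-dimensional in the sense of Kimura and O'Sullivan.\\
b) $Z(X,t)$ is a quotient of two polynomials of $K_0(k)[t]$, each with constant term $1$ and
invertible leading coefficient.\\
c) If $X$ is smooth projective, of pure dimension $d$ and Euler characteristic $\chi$, then
\[Z(X,\L^{-d}t^{-1})=\delta\,(-t)^\chi Z(X,t)\]
for some $\delta\in K_0(k)$ such that $\delta^2=\L^{d\chi}$.
\end{Th}

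The proof gives a recursive formula for $Z(X,t)$ in terms of hyperplane sections, with explicit
degrees: see Corollary \ref{c.rec}. It rests on the following theorem, in which nothing is
assumed about the motive or the Chow groups of $X$.

\begin{Th}[cf. Theorem \ref{t.even}]\label{tcover} Assume Conjecture $B$. Let $X$ be a smooth
projective complex variety, and let $Y\to X$ be a cyclic cover, totally ramified along a smooth
ample divisor and \'etale elsewhere. Then $h(Y)\simeq h(X)\oplus M$ for a finite-dimensional
Chow motive $M$.
\end{Th}

Both theorems are conditional. They also fall short of what one would like to deduce from
Conjecture $B$, namely the finite dimensionality of all Chow motives and the conservativity of
the Betti realisation. I do not prove these statements; \S\ref{s.missing} says what is missing.

\subsection*{Notation} All fields have characteristic $0$, and varieties are quasi-projective.
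The field of coefficients $\Lambda$ is $\Q$ or $\bar\Q\subset\C$. We write $\DA(S,\Lambda)$ for
the category of \'etale motives over $S$, with unit object $\un$, and use the six operations
freely \cite{ayoub,cd}. If $S=\Spec k$, its constructible objects form Voevodsky's rigid category
$\DM_\gm(k,\Lambda)$.

For $p:U\to\Spec k$ and $\sM\in\DA(U,\Lambda)$, we put
\[R\Gamma(U,\sM)=p_*\sM,\quad R\Gamma_c(U,\sM)=p_!\sM,\quad h(U)=p_*\un,\quad h_c(U)=p_!\un.\]
Let $\L=\un(-1)[-2]$. Chow motives are identified with the direct summands of the objects
$h(Y)\otimes\L^{a}$, for $Y$ smooth projective and $a\in\Z$. A $\otimes$-functor is a strong
symmetric monoidal functor. ``Snc'' means simple normal crossings.

\section{General overview}

\subsection{Earlier work} Kapranov \cite{kapranov} introduced $Z(X,t)$ with coefficients in the
Grothendieck ring of varieties, and proved its rationality for curves. Larsen and Lunts showed
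that it can be irrational in that ring \cite{ll1}, even after inverting $\L$ \cite{ll2}. With
coefficients in Chow motives, rationality is expected: Andr\'e observed that it holds if $h(X)$
is finite-dimensional \cite[Ch. 13]{andre}. The functional equation was obtained by Heinloth
\cite{heinloth} for abelian varieties and by Kahn \cite{kahnzeta} for finite-dimensional
motives.

Finite dimensionality \cite{kimura} is known for motives of abelian type. For surfaces with
$p_g=0$ it follows from the recently announced proof of Bloch's conjecture \cite{oai}. In general
it follows from the standard conjectures together with the Bloch--Beilinson conjectures
\cite[Ch. 12]{andre}. The point of Theorem \ref{tmain} is to do without the latter.

Two results are close to ours. Ayoub \cite{ayoubcons} showed that the conservativity of motivic
nearby cycles, a conjecture of the second kind, implies that every geometric motive is killed by
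some Schur functor. We borrow from him the idea of reaching arbitrary varieties as limits of
finite-dimensional motives. Voisin \cite{voisin} used Conjecture $B$ to pass from homological to
rational equivalence on the square of a general complete intersection, in a variety with trivial
Chow groups. Her method is to spread cycles out over the universal family, and we use it in
\S\ref{s.end}.

\subsection{A reading guide} Spreading out controls cycles on the $r$-th power of a general member
of a linear system only if the system separates $r$ points. The relation to be proven lives on
a power which exceeds the Betti number, far beyond that range. We get round this as follows.

\begin{enumerate}
\item In \S\ref{s.kummer} we define the motives $V$ which occur in Theorem \ref{tcover}.
\item In \S\ref{s.nearby} we exhibit $V$ as an eigenspace of monodromy in the limit of a much
larger motive $V'$ of the same kind.
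\item In \S\ref{s.generic} we show that low tensor powers of a generic $V'$ have only the obvious
endomorphisms. On the other hand, Conjecture $B$ provides a special endomorphism $\rho$ of a high
exterior power of $V'$.
\item In \S\ref{s.proof} we take a partial trace of $\rho$. It must be a nonzero multiple of the
antisymmetriser, and its limit vanishes on a tensor power of $V$. This proves Theorem
\ref{tcover}.
\item In \S\ref{s.zeta} one more degeneration gives Theorem \ref{tmain}.
\end{enumerate}

\section{Finite dimensionality: a review}

\subsection{Even objects} An object $E\in\DM_\gm(k,\Lambda)$ is \emph{even} if $\bigwedge^nE=0$
for some $n$, and \emph{odd} if $E[1]$ is even. It is \emph{finite-dimensional} if it is the
direct sum of an even and an odd object. Even objects are stable under direct sums, direct
summands, tensor products and $\otimes$-functors. We shall use:

\begin{prop}[\cite{kimura}, {\cite[\S 9]{ak}}, \cite{kahnzeta}]\label{p.even} Let $E$ be even.
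Then its dimension $n=\tr(1_E)$ is an integer $\ge 0$, one has $\bigwedge^{n+1}E=0$, the object
$\bigwedge^nE$ is invertible, and
\[\textstyle\bigwedge^{n-i}E\simeq \bigwedge^nE\otimes\bigwedge^iE^\vee\qquad(0\le i\le n).\]
\end{prop}

\begin{lemma}\label{l.ext} The vanishing of an object of $\DM_\gm(k,\Lambda)$, and hence its
evenness, may be checked after extending $k$ and $\Lambda$.
\end{lemma}

\begin{proof} Extending $\Lambda$ extends scalars on Hom groups. If an object vanishes over an
extension of $k$, then by continuity it vanishes over a nonempty $k$-variety, hence over a finite
extension of $k$. A transfer argument concludes.
\end{proof}

\subsection{Zeta functions}\label{s.zetadef} By Bondarko \cite{bondarko},
$K_0(k)=K_0(\DM_\gm(k,\Q))$; the class of a variety $X$ is $[X]=[h_c(X)]$. For
$M\in\DM_\gm(k,\Q)$, put
\[Z(M,t)=\sum_{n\ge0}[\Sym^nM]\,t^n.\]
This is multiplicative in exact triangles \cite{gul}, so it only depends on $[M]$. One has
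$Z(X,t)=Z(h_c(X),t)$, cf. \cite{dbna}.

If $E$ is even of dimension $n$, then
\begin{equation}\label{eq.P}
P(E,t):=Z(E,t)^{-1}=Z(E[1],t)=\sum_{i=0}^n[{\textstyle\bigwedge^iE}]\,(-t)^i
\end{equation}
is a polynomial with invertible leading coefficient, and Proposition \ref{p.even} gives
\begin{equation}\label{eq.fe}
P(E,t)=[{\textstyle\bigwedge^nE}]\,(-t)^n\,P(E^\vee,t^{-1}).
\end{equation}

\section{Kummer motives}\label{s.kummer}

Until the end of \S\ref{s.proof}, $\Lambda=\bar\Q$ and $k$ is a countable algebraically closed
subfield of $\C$. Countable extensions of $k$ are embedded in $\C$ over $k$ whenever a Betti
realisation is needed.

\subsection{Characters and exponents} Let $U$ be a smooth variety over an extension of $k$, let
$\pi:\tilde U\to U$ be an \'etale cover with finite abelian group $G$, and choose a homomorphism
$G\to\Lambda^*$. The corresponding summand $\sL$ of $\pi_*\un$ is an invertible object of
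$\DA(U,\Lambda)$. We call such an object a \emph{character on $U$}. If $U=X-D$, with $X$ smooth and
$D$ snc, the local monodromy of $\sL$ around a component of $D$ is $\exp(2\pi i\gamma)$ for some
$\gamma\in\Q/\Z$. We call $\gamma$ the \emph{exponent} of $\sL$ along this component.

For $\alpha\in\Q/\Z$, let $\sK_\alpha$ be the character on $\G_{m,k}$ with exponent $\alpha$ at $0$.
If $e_m$ is the $m$-th power map of $\G_m$, then
\[e_{m*}\un=\bigoplus_{m\alpha=0}\sK_\alpha.\]
For a unit $F$ on $U$ we write $F^\alpha=F^*\sK_\alpha$. Since $e_m$ induces an automorphism of the
rational motive of $\G_m$, the projection $p:T\times\G_m\to T$ satisfies, for any $T$,
\begin{equation}\label{eq.acyclic}
p_*\sK_\alpha=p_!\sK_\alpha=0\qquad(\alpha\ne0).
\end{equation}

\begin{lemma}\label{l.clean} Let $X$ be smooth, $D$ an snc divisor and $\sL$ a character on $X-D$.
Let $j:X-D\to X$ be the inclusion. Then $j_*\sL$ restricts to $0$ on every component of $D$ along
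which the exponent of $\sL$ is nonzero.
\end{lemma}

\begin{proof} The question is \'etale local on $X$. By Abhyankar's lemma and smooth base change,
we may assume that $j$ is the inclusion of $\G_m^n$ in $\A^n$ and that
$\sL=\sK_{\gamma_1}\boxtimes\dots\boxtimes\sK_{\gamma_n}$. The K\"unneth formula for direct images
\cite{jy} reduces us to $n=1$. Let $i$ be the inclusion of $0$. As $e_m$ extends to a finite map of
$\A^1$, totally ramified at $0$, we have
\[\bigoplus_{m\alpha=0}i^*j_*\sK_\alpha=i^*j_*e_{m*}\un\simeq i^*j_*\un=\un\oplus\un(-1)[-1].\]
The summand $\alpha=0$ is already isomorphic to the right hand side. Since $\End(\un)=\Lambda$,
the other summands vanish.
\end{proof}

\subsection{Ramified triples}

\begin{defn} A \emph{ramified triple} $(X,D,\sL)$ consists of a smooth projective geometrically
connected variety $X$ of dimension $d\ge1$, an snc divisor $D$ with a distinguished ample
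component $D_0$, and a character $\sL$ on $U=X-D$ all of whose exponents are nonzero. We write
$\gamma_0$ for the exponent along $D_0$. The \emph{motive} of the triple is
\[V=R\Gamma_c(U,\sL)[d].\]
\end{defn}

\begin{lemma}\label{l.triple} a) $R\Gamma_c(U,\sL)\iso R\Gamma(U,\sL)$, and $V[-d]$ is a Chow
motive.\\
b) The Betti realisation of $V$ is concentrated in degree $0$. Its dimension is
$(-1)^d\chi(U)$, independently of $\sL$.
\end{lemma}

\begin{proof} The isomorphism follows from Lemma \ref{l.clean}. It factors through $h(Y)$, where
$Y$ is a smooth projective compactification of a cover $\tilde U$ defining $\sL$; hence a). The
variety $U$ is affine, so b) follows from a) and the vanishing of $H^i$ for $i>d$ and of $H^i_c$
for $i<d$.
\end{proof}

\section{Nearby cycles}\label{s.nearby}

\subsection{Ayoub's functors}\label{s.psi} We recall what we need from
\cite[\S\S3.1--3.6]{ayoub}; see also \cite{ayoubcons}. Let $s$ be the coordinate on $\A^1_k$. Let
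$f:\sX\to\A^1_k$ be a morphism, let $i$ be the inclusion of $f^{-1}(0)$ and $j$ that of its
complement. The unipotent nearby cycles are
\[\Upsilon_f(\sM)=i^*j_*(\sM\otimes f^*\Log).\]
Here $\Log$ is a commutative algebra over $\G_m$, and a homotopy colimit of successive extensions
of Tate twists of $\un$. These functors have the following properties.

\begin{enumerate}
\item They commute with projective direct images and with smooth inverse images.
\item If $f$ is smooth, then $\Upsilon_f(\un)=\un$.
\item Suppose that $\sX$ is smooth and that $f^{-1}(0)=Y_1+Y_2$ is reduced, with $Y_1,Y_2$ smooth
and transverse. Then $\Upsilon_f(\un)|_{Y_1}=v_*\un$, where $v$ is the inclusion of $Y_1-Y_2$ in
$Y_1$.
\item If $\sM$ is a character on the whole of $\sX$, then
$\Upsilon_f(j^*\sM)=i^*\sM\otimes\Upsilon_f(\un)$, by the projection formula.
\end{enumerate}

For $f$ the identity, we get a functor $\Upsilon$ which only depends on germs at $0$. The total
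nearby cycles are $\Psi=\hocolim_m\Upsilon\circ e_m^*$.

\begin{thm}[Ayoub {\cite[\S3.5]{ayoub}}]\label{t.ayoub} $\Psi$ defines a $\otimes$-functor
\[\Psi:\DM_\gm(k(s),\Lambda)\to\DM_\gm(k,\Lambda).\]
\end{thm}

All this holds over any field of characteristic $0$, and also for $\Lambda=\Q$. Since
$e_m^*\Log\simeq\Log$, we may write
\[\Psi(M)=i^*j_*(M\otimes\Log\otimes\hocolim_m e_{m*}\un),\]
and the tensor structure comes from the multiplications of the last two factors. In particular,
$\Upsilon$ is a direct summand of $\Psi$.

In our present situation, the algebra $\hocolim_m e_{m*}\un=\bigoplus_\alpha\sK_\alpha$ is graded
by $\Q/\Z$. Hence $\Psi$ is a $\otimes$-functor to \emph{$\Q/\Z$-graded} objects:
\begin{equation}\label{eq.grading}
\Psi=\bigoplus_{\beta\in\Q/\Z}\Psi_\beta,\qquad \Psi_\beta(M)=\Upsilon(M\otimes s^{-\beta}).
\end{equation}
If $M$ comes from $k$, then $\Psi(M)=M$, placed in degree $0$. If $\sA$ is a character on
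$\Spec k(s)$, then $\Psi(\sA)$ is concentrated in a single degree, the exponent of $\sA$ at $0$.
Both facts follow from (2), the projection formula and Lemma \ref{l.clean}.

\subsection{A degeneration}\label{s.deg} Let $X$ be smooth projective and let $D=D_0+D'$ be an snc
divisor, with $D_0$ smooth. For $e\ge1$ we view
\[A_e=H^0(X,\mathcal{O}(eD_0))\]
as a space of functions on $X-D_0$. Say that $H\in A_e$ is \emph{transverse} if its zero divisor
$Z$, as a section of $\mathcal{O}(eD_0)$, is smooth and $D+Z$ is snc. Given such an $H$, put
\[F=1+s^eH.\]

Let $f:\sX\to\A^1$ be the blow-up of $X\times\A^1$ along $D_0\times0$. Its special fibre is
$Y_1+Y_2$, where $Y_1\simeq X$ and $Y_2$ is the exceptional divisor. Let $\sD_0$ and $\sD'$ be the
strict transforms of $D_0\times\A^1$ and $D'\times\A^1$, and let $\sZ$ be the closure of
$\{F=0\}$.

\begin{lemma}\label{l.snc} The divisor $Y_1+Y_2+\sD_0+\sD'+\sZ$ is snc over a neighbourhood of
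$0\in\A^1$. The divisor of $F$ is $\sZ-e\sD_0$; it does not meet $Y_1$, and $F=1$ on $Y_1$.
\end{lemma}

\begin{proof} Let $\sigma$ be a local equation of $D_0$, and write $H=g/\sigma^e$. In the chart
$s=\sigma y$ we have
\[Y_1=\{y=0\},\qquad Y_2=\{\sigma=0\},\qquad F=1+y^eg.\]
This settles the points of $Y_1$. In the chart $\sigma=su$ we have
\[Y_2=\{s=0\},\qquad \sD_0=\{u=0\},\qquad F=(u^e+g)/u^e.\]
On $Y_2$, the function $g$ and the equations of $\sD'$ come from $D_0$. At a point of $\sZ\cap Y_2$
with $u\ne0$, transversality holds because $\partial(u^e+g)/\partial u\ne0$. At a point with $u=0$,
it holds because $D+Z$ is snc. We conclude by the properness of $f$.
\end{proof}

\subsection{The limit motive} Suppose now that $(X,D,\sL)$ is a ramified triple over $k$, with
motive $V$. Let $\alpha\in\Q/\Z$ satisfy $\alpha\ne0$ and $e\alpha\ne\gamma_0$. Adding $\{F=0\}$ to
$D$, and replacing $\sL$ by $\sL'=\sL\otimes F^\alpha$, we get a ramified triple over $k(s)$. Let
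$V'$ be its motive.

\begin{prop}\label{p.limit} $\Psi_0(V')\simeq V$, and $\Psi_\beta(V')=0$ for
$\beta\notin\{0,\gamma_0\}$.
\end{prop}

\begin{proof} Let $J$ be the inclusion in $\sX$ of the complement of the divisor of Lemma
\ref{l.snc}. By Lemma \ref{l.triple} a) and property (1) of \S\ref{s.psi},
\[\Psi_\beta(V')=R\Gamma(Y_1\cup Y_2,\sN_\beta)[d],\qquad
\sN_\beta=i^*J_*(\sL'\otimes s^{-\beta}\otimes\Log).\]
The exponents of $\sL'\otimes s^{-\beta}$ are
\[-\beta\text{ along }Y_1,\quad \gamma_0-\beta\text{ along }Y_2,\quad
\gamma_0-e\alpha\text{ along }\sD_0,\quad\alpha\text{ along }\sZ,\]
and they are those of $\sL$ along $\sD'$. Since $J_*$ commutes with direct sums and $\Log$ is built
from Tate twists of $\un$, Lemma \ref{l.clean} shows that $\sN_\beta$ vanishes on each component
with nonzero exponent. So $\sN_\beta=0$ if $\beta\notin\{0,\gamma_0\}$.

For $\beta=0$, only the exponent along $Y_1$ is zero. Thus $\sN_0$ is the extension by zero of its
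restriction to the open subset $U\subset Y_1$. Near $U$, the map $f$ is smooth and $\sL'$ extends
to a character whose restriction to $U$ is $\sL$. By properties (2) and (4), $\sN_0|_U=\sL$.
\end{proof}

\section{The generic twist}\label{s.generic}

\subsection{Endomorphisms of low tensor powers}\label{s.end} Let $(X,D,\sL)$ be a ramified triple
over $k$, and suppose $eD_0$ very ample. View $A_e$ as an affine space over $k$, with function
field $K$ and generic point $F$. By Bertini's theorem, $F$ is transverse. Put
\[U_F=U_K-\{F=0\},\qquad\sL_F=\sL\otimes F^\alpha,\qquad V_F=R\Gamma_c(U_F,\sL_F)[d],\]
where $\alpha\ne0$ and $e\alpha\ne\gamma_0$. Then $V_F$ is the motive of a ramified triple over $K$.

The next proposition is unconditional. It combines Voisin's spreading out \cite{voisin} with the
usual computation of the moments of a family of character sums, cf. \cite{katz}. The twist by
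$F^\alpha$ is what removes the Chow groups of $X$ from the answer.

\begin{prop}\label{p.end} Let $r\ge1$. Assume that
\begin{enumerate}
\item evaluation of $A_e$ at any $2r$ distinct points of $U$ is surjective;
\item $\alpha$ has order $>r$;
\item $\dim V_F\ge r$.
\end{enumerate}
Then $\Lambda[\fS_r]\iso\End(V_F^{\otimes r})$.
\end{prop}

\begin{proof} By (3) and Lemma \ref{l.triple} b), the permutations are linearly independent in
the Betti realisation. So it suffices to show that $\dim\End(V_F^{\otimes r})\le r!$.

For a character $\sM$ on a smooth variety $T$, put
\[CH^c(T,\sM)=\Hom(\un,\sM(c)[2c]).\]
This is an eigenspace in the Chow group of a cover of $T$. These groups are therefore homotopy
invariant, vanish for $c<0$, and have the usual localisation sequences. By Poincar\'e duality,
Lemma \ref{l.triple} a) and the K\"unneth formula,
\[\End(V_F^{\otimes r})=CH^{dr}(U_F^{2r},\sM),\qquad
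\sM=(\sL_F^{-1})^{\boxtimes r}\boxtimes\sL_F^{\boxtimes r}.\]
Now $U_F^{2r}$ is the generic fibre, over $A_e$, of the smooth $k$-variety
\[T=\{(F,x_1,\dots,x_{2r})\in A_e\times U^{2r}\mid F(x_i)\ne0\text{ for all }i\},\]
and $\sM$ extends to $T$ by the same formula. The restriction map from $CH^{dr}(T,\sM)$ is
surjective, so it is enough to bound the dimension of this group.

For a partition $\pi$ of $\{1,\dots,2r\}$ into $m$ blocks, let $T_\pi\subset T$ be the locus where
$x_i=x_j$ exactly when $i$ and $j$ lie in the same block. The $T_\pi$ form a stratification. Let
$U^{(m)}$ be the variety of $m$-tuples of distinct points of $U$. By (1), the map
\[T_\pi\to U^{(m)}\times\G_m^m,\qquad (F,(x_b)_{b\in\pi})\mapsto((x_b),(F(x_b)))\]
is a torsor under a vector bundle. So $T_\pi$ is smooth and connected, of codimension $d(2r-m)$,
and the localisation sequences give
\[\dim CH^{dr}(T,\sM)\le\sum_\pi\dim CH^{d(m-r)}(T_\pi,\sM).\]

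For a block $b$, let $n_b$ be the number of its elements $>r$ minus the number of its elements
$\le r$. The restriction of $\sM$ to $T_\pi$ is the inverse image of the external product of the
$\sL^{\otimes n_b}$ and the $\sK_{n_b\alpha}$. Since $|n_b|\le r$, assumption (2) and
\eqref{eq.acyclic} show that $R\Gamma(T_\pi,\sM)=0$ as soon as some $n_b$ is nonzero.

If all $n_b$ vanish, every block has at least two elements, so $m\le r$. The term indexed by $\pi$
is then $0$ unless $m=r$. In that case $\pi$ is one of the $r!$ matchings of $\{1,\dots,r\}$ with
$\{r+1,\dots,2r\}$, and $CH^0(T_\pi,\sM)=\Lambda$.
\end{proof}

\subsection{Motives of rank one} The following is the only place where Conjecture $B$ is used.

\begin{prop}\label{p.det} Assume Conjecture $B$. Let $K/k$ be finitely generated, and let $\Delta$
be a shift of a Chow motive over $K$, with one-dimensional Betti realisation. Then $\Delta$ has an
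endomorphism with nonzero trace which factors through $M_K\otimes\sA$, for some
$M\in\DM_\gm(k,\Lambda)$ and some character $\sA$ on $\Spec K$.
\end{prop}

\begin{proof} After twisting and shifting, $\Delta$ is a direct summand of $h(Y)$ for a smooth
projective $K$-variety $Y$. Spread out $Y$ and the projector to a smooth projective morphism
$q:\sY\to S$, where $S$ is smooth over $k$ with function field $K$. Then $\Delta$ defines a direct
summand of rank one of a local system $R^iq_*\Lambda$ on $S(\C)$. By \cite[Cor. 4.2.8]{hodge2}, its
monodromy is finite. It is thus trivialised by a cyclic cover $S'\to S$, which is defined over $k$.
Let $G$ be its group and $K'=k(S')$.

Let $\bar\sY$ be a smooth projective compactification of $\sY\times_SS'$ over $k$, and put
$M=h(\bar\sY)$. By the theorem of the fixed part \cite[Th. 4.1.1]{hodge2}, the composition
\[a:M_{K'}\to h(Y)_{K'}\to\Delta_{K'}\]
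is surjective in cohomology.

Under Conjecture $B$, homological and numerical equivalence agree over $\C$ \cite{kleiman}, so
homological motives form a semi-simple abelian category \cite{jannsen}. Hence there is a morphism
of Chow motives $b:\Delta_\C\to M_\C$ such that $ab$ is the identity in cohomology. In particular
$\tr(ab)\ne0$. By specialising $b$ to a finite extension of $K'$ and taking its transfer, we may
assume that $b$ is defined over $K'$, and still $\tr(ab)\ne0$.

The pairing $(a,b)\mapsto\tr(ab)$ between $\Hom(M_{K'},\Delta_{K'})$ and
$\Hom(\Delta_{K'},M_{K'})$ is $G$-invariant. As $G$ is abelian, we may therefore replace $a$ and
$b$ by eigenvectors for two mutually inverse characters of $G$. By Galois descent, they then come
from morphisms $M_K\otimes\sA\to\Delta$ and $\Delta\to M_K\otimes\sA$.
\end{proof}

\section{A proof of Theorem \ref{tcover}}\label{s.proof}

\subsection{Evenness}

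\begin{thm}\label{t.even} Assume Conjecture $B$. Then the motive $V$ of any ramified triple
$(X,D,\sL)$ is even.
\end{thm}

\begin{proof} Any triple descends to a countable field, so by Lemma \ref{l.ext} we may work over
$k$ as above. Put
\[N=\dim V=(-1)^d\chi(U),\qquad r=N+1.\]
Let $e_0D_0$ be very ample, and let $e$ be a multiple of $e_0$ with $e\ge2re_0$. Then assumption
(1) of Proposition \ref{p.end} holds. The integer
\[n=\dim V_F=(-1)^d\chi(U_F)\]
is a polynomial in $e$ with leading term $(D_0^d)e^d$. We fix $e$ so large that $n\ge r$. Note that
$N$, $e$ and $n$ have been chosen in terms of $(X,D,D_0)$ alone: they depend neither on $\sL$ nor
on $\alpha$.

\medskip
1) \emph{Suppose first that $\gamma_0$ has order $>n$.} Choose $\alpha$ of order $>r$ with
$e\alpha\ne\gamma_0$, so that Proposition \ref{p.end} applies.

By Lemma \ref{l.triple}, Proposition \ref{p.det} applies to $\Delta=\bigwedge^nV_F$. Let $\rho$ be
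the resulting endomorphism. We extend it by $0$ to $V_F^{\otimes n}$, and let
\[\rho_r\in\End(V_F^{\otimes r})\]
be its partial trace over the last $n-r$ factors. Then $\tau\rho_r=\operatorname{sgn}(\tau)\rho_r$
for $\tau\in\fS_r$, and $\tr(\rho_r)=\tr(\rho)\ne0$. By Proposition \ref{p.end},
\begin{equation}\label{eq.partial}
\rho_r=c\,\varepsilon_r,\qquad c\in\Lambda^*,
\end{equation}
where $\varepsilon_r\in\Lambda[\fS_r]$ is the antisymmetriser.

We now let $F$ degenerate. Let $k_1$ be an algebraic closure of $K$, and let
$H\in A_e\otimes k_1$ be the generic point. Then $1+s^eH$ is again generic over $k$, as one sees by
setting $s=1$. So $F\mapsto1+s^eH$ defines a $k$-embedding $K\to k_1(s)$. Base change along this
embedding, followed by $\Psi$, gives a $\otimes$-functor $\Phi$ from $\DM_\gm(K,\Lambda)$ to
$\Q/\Z$-graded objects of $\DM_\gm(k_1,\Lambda)$. By Proposition \ref{p.limit},
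\[\Phi(V_F)=V_1\oplus W,\]
where $V_1=V_{k_1}$ has degree $0$ and $W$ has degree $\gamma_0$.

Write
\[\Phi(V_F)^{\otimes n}=\bigoplus_{a=0}^nC_a,\]
where $C_a$ is the sum of the tensor products with exactly $a$ factors $V_1$. It has degree
$(n-a)\gamma_0$, and these degrees are pairwise distinct. Now $\Phi(\rho)$ factors through
$\Phi(M_K\otimes\sA)$, which is concentrated in a single degree by \S\ref{s.psi}. Hence $\Phi(\rho)$
vanishes on all the $C_a$ but one, say $C_{a_0}$. It is therefore an endomorphism of
\[\textstyle\bigwedge^{a_0}V_1\otimes\bigwedge^{n-a_0}W,\]
extended by $0$. Its trace is $\tr(\rho)\ne0$, so the Betti realisation of $\bigwedge^{a_0}V_1$ is
nonzero. By Lemma \ref{l.triple} b), this gives $a_0\le N<r$.

Let $p$ be the projector of $\Phi(V_F)$ onto $V_1$. The image of $p^{\otimes r}\otimes1$ lies in
$\bigoplus_{a\ge r}C_a$, so
\[\Phi(\rho)\circ(p^{\otimes r}\otimes1)=0.\]
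Take the partial trace over the last $n-r$ factors. As $\Phi$ commutes with partial traces,
\eqref{eq.partial} yields
\[c\,\varepsilon_r\circ p^{\otimes r}=0.\]
This says that $\bigwedge^rV_1=0$. By Lemma \ref{l.ext}, $V$ is even.

\medskip
2) \emph{The general case.} Choose a transverse $H\in A_{e_0}$ and put $F=1+s^{e_0}H$. Let $n'$ be
the integer attached, at the beginning of the proof, to $(X,D+\{F=0\},D_0)$ over an algebraic
closure of $k(s)$. Let $\ell>n'$ be a prime number dividing neither $e_0$ nor the order of
$\gamma_0$, and let $\alpha=1/\ell$. The exponent of $\sL\otimes F^\alpha$ along $D_0$ is
$\gamma_0-e_0\alpha$, whose order is a multiple of $\ell$. By 1) and Lemma \ref{l.ext}, the motive
$V'$ of this new triple is even. By Proposition \ref{p.limit}, $V$ is a direct summand of
$\Psi(V')$, which is even by Theorem \ref{t.ayoub}.
\end{proof}

\subsection{Cyclic covers}

\begin{proof}[Proof of Theorem \ref{tcover}] We may assume $X$ connected, of dimension $d\ge1$. Let
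$D$ be the branch divisor. It is connected if $d\ge2$, and is a set of points if $d=1$; in both
cases it has an ample component. Let $M$ be the complement of $h(X)$ in $h(Y)$. Since $Y\to X$ is
an isomorphism over $D$ on reduced schemes,
\[M\otimes\bar\Q=\bigoplus_\sL R\Gamma_c(X-D,\sL),\]
where $\sL$ runs through the nontrivial characters of the cover. Total ramification means that all
their exponents are nonzero. So $M[d]$ is even, by Theorem \ref{t.even} and Lemma \ref{l.ext}.
\end{proof}

\begin{cor}\label{c.full} Assume the Hodge conjecture. Then the Hodge realisation is full and
conservative on the rigid pseudo-abelian $\otimes$-category of Chow motives generated by the
motives $M$ of Theorem \ref{tcover}.
\end{cor}

\begin{proof} Fullness is the Hodge conjecture. All objects of this category are
finite-dimensional, so their homologically trivial endomorphisms are nilpotent \cite{kimura}.
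Together with fullness, this gives conservativity.
\end{proof}

\section{Rationality and the functional equation}\label{s.zeta}

In this section $k$ is any field of characteristic $0$, $\Lambda=\Q$, and Conjecture $B$ is
assumed.

\subsection{Removing the twist} We let two hyperplane sections collide, in such a way that their
exponents cancel. The limit is a variant of Beilinson's maximal extension \cite{glue}.

Let $X$ be smooth projective of pure dimension $d\ge1$. Let $D_0$ and $Z$ be two smooth and
transverse hyperplane sections, and put $B=D_0\cap Z$.

\begin{prop}\label{p.cell} There are an even object $E\in\DM_\gm(k,\Q)$, a $\G_m$-torsor $B'\to B$,
and exact triangles
\begin{gather*}
C\to E[-d]\to h(X-D_0)\by{+1},\\
h_c(D_0-B)[-1]\to C\to h_c(B')\by{+1}.
\end{gather*}
\end{prop}

\begin{proof} We may assume $k$ finitely generated. Apply \S\ref{s.deg} with $D=D_0$, $e=1$ and $H$
a section with zero divisor $Z$. The character $F^{1/2}$ is defined over $k$ with rational
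coefficients, and its exponents along $\sD_0$ and $\sZ$ are $1/2$. Let
\[V'=R\Gamma_c\bigl((X-D_0)_{k(s)}-\{F=0\},F^{1/2}\bigr)[d].\]
After extending the base field and the coefficients, $V'$ becomes a sum of motives of ramified
triples, one for each component of $X$. It is therefore even, by Theorem \ref{t.even} and Lemma
\ref{l.ext}. So is $E=\Upsilon(V')$, which is a direct summand of $\Psi(V')$.

As in the proof of Proposition \ref{p.limit}, we have $E[-d]=R\Gamma(Y_1\cup Y_2,\sN)$ with
$\sN=i^*J_*(F^{1/2}\otimes\Log)$, and $\sN$ vanishes on $\sD_0\cup\sZ$. (Lemma \ref{l.clean} may be
checked over $\bar k$.) Outside $\sD_0\cup\sZ$, the function $F$ is a unit, and $F=1$ on $Y_1$. By
properties (2), (3) and (4) of \S\ref{s.psi}, we find
\[R\Gamma(Y_1,\sN)=h(X-D_0),\qquad\sN|_{Y_2^\circ}=F^{1/2},\]
where $Y_2^\circ=Y_2-(Y_1\cup\sD_0\cup\sZ)$. This gives the first triangle, with
$C=R\Gamma_c(Y_2^\circ,F^{1/2})$.

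In the coordinates of Lemma \ref{l.snc}, $Y_2^\circ$ is defined over $D_0$ by $y\ne0$ and
$F=1+yg\ne0$. Over $B$, where $g=0$, it is a $\G_m$-torsor $B'$ on which $F=1$. Over $D_0-B$, the
function $F$ identifies it with $(D_0-B)\times(\G_m-\{1\})$. By \eqref{eq.acyclic},
\[R\Gamma_c(\G_m-\{1\},\sK_{1/2})=\un[-1].\]
This gives the second triangle.
\end{proof}

\begin{cor}\label{c.rec} We have
\[Z(X,t)=P(t)^{(-1)^{d+1}}\,\frac{Z(D_0,t)\,Z(D_0,\L t)}{Z(B,\L t)},\]
where $P\in K_0(k)[t]$ has invertible leading coefficient and degree
\[(-1)^d\bigl(\chi(X)-2\chi(D_0)+\chi(B)\bigr).\]
\end{cor}

\begin{proof} The Gysin triangle gives $[h(X-D_0)]=[X]-\L[D_0]$, and $[B']=(\L-1)[B]$. Hence
Proposition \ref{p.cell} yields
\[(-1)^d[E]=[X]-(1+\L)[D_0]+\L[B].\]
Take $P(t)=P(E,t)$, as in \eqref{eq.P}.
\end{proof}

The degree of $P$ is the number of singular members in a Lefschetz pencil of hyperplane sections
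of $X$.

\subsection{A proof of Theorem \ref{tmain}} Let $\sT$ be the smallest strictly full triangulated
subcategory of $\DM_\gm(k,\Q)$ containing the even objects; we do not add direct summands. It is
stable under Tate twists.

a) We show that $h_c(X)\in\sT$ by induction on $d=\dim X$. If $d=0$, then $h_c(X)$ is even by Lemma
\ref{l.ext}. Let $d\ge1$. By resolution of singularities and the localisation triangles, we may
assume $X$ smooth projective and connected. By induction, $\sT$ contains $h(D_0)$, $h(B)$ and
$h_c(D_0-B)$, hence also $h_c(B')$. By Proposition \ref{p.cell} it contains $h(X-D_0)$, and by the
Gysin triangle it contains $h(X)$.

b) By a), $[X]=[E]-[E']$ for two even objects $E$ and $E'$. By \S\ref{s.zetadef},
\[Z(X,t)=P(E',t)/P(E,t).\]

c) We compute in the ring obtained from $K_0(k)[t,t^{-1}]$ by inverting the polynomials whose
constant and leading coefficients are units. Put $n=\dim E$, $n'=\dim E'$ and
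\[\textstyle\delta=[\bigwedge^nE]\,[\bigwedge^{n'}E']^{-1}.\]
Then $n-n'=\chi$. Poincar\'e duality gives $[E^\vee]-[E'^\vee]=\L^{-d}[X]$. Hence, by
\eqref{eq.fe},
\[Z(X,\L^{-d}t^{-1})=\frac{P(E'^\vee,t^{-1})}{P(E^\vee,t^{-1})}=\delta\,(-t)^\chi Z(X,t).\]
Applying this identity twice, we get $\delta^2=\L^{d\chi}$.\qed

\begin{remark} Part a) is stronger than the statement that $h_c(X)$ is killed by a Schur functor.
The latter only provides a determinantal form of rationality, see \cite{mw}.
\end{remark}

\subsection{What is missing for conservativity}\label{s.missing} Proposition \ref{p.cell} builds
$h(X)$ from an even or odd object and from motives of smaller dimension. But an extension of an even
object by an odd one need not be finite-dimensional \cite{mazza}, so this does not show that $h(X)$
is finite-dimensional.

In Proposition \ref{p.limit} the limit split because $\gamma_0\ne0$. The motive $h(X)$ appears when
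$\gamma_0=0$, and the grading \eqref{eq.grading} then separates nothing. In particular, the
arguments above do not exclude a nonzero direct summand of $h(X)$ with zero cohomology. Whether
Conjecture $B$ excludes such summands is left open.

\end{document}
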